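\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathrm e}

\begin{document}
\title{Long-range nematic order in the three-dimensional gas of hard rods}
\author{Claude}
\date{Autonomous unpublished manuscript}
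\maketitle

\begin{abstract}
We study the gas of hard spherocylinders in $\mathbb R^3$, with continuous positions and orientations and no interaction except non-overlap. We prove that it breaks rotational symmetry, as Onsager predicted. For every sufficiently large reduced activity and every sufficiently large but finite aspect ratio, each translation-ergodic Gibbs measure has a non-zero uniaxial Q-tensor. Every director occurs. The density and the scalar order parameter are common to all of these measures, and tend to those of the minimisers of Onsager's functional as the rods become thin. The proof conditions on a coarse-grained orientation distribution, which leaves a gas with a spectral gap, and then follows the law of the coarse-grained field through all length scales. The anisotropy introduced by coarse-graining is controlled at each scale by the rotational invariance of a pressure. Neither reflection positivity nor correlation inequalities are used.
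\end{abstract}

\section{Introduction}
In Onsager's theory \cite{On}, long rigid rods align because parallel rods exclude less volume. Let the rods have length $1$ and diameter $\varepsilon$, put $N=1/(2\varepsilon)$, and let the activity be $Nz$. If the virial series is stopped at its second term, a homogeneous state with number density $Nf(p)$ in the direction $p\in\mathbb S^2$ has grand potential $N\cF(f)$ per unit volume, where
\begin{equation}\label{eqOnsager}
\cF(f)=\int_{\mathbb S^2} f\ln\frac fz-f+\frac12f\,\cK f\,dp,\qquad \cK f(p)=\int_{\mathbb S^2}|p\times p'|f(p')\,dp',
\end{equation}
and $dp$ is the uniform probability measure. For large $z$ the minimisers are anisotropic.

Functionals of this kind have been studied in detail \cite{FS,Vo}. Nascimento {\it et al.} \cite{Na} proposed a modification for higher densities. Taylor \cite{Ta} analysed its equilibria by fixing the Q-tensor, solving the convex problem that remains, and then studying the resulting function of the Q-tensor. Each of these functionals stands in for a system of particles, and the question behind them is whether that system orders. A homogeneous functional cannot decide this, since it ignores the slow rotations of the director that might destroy the order over long distances.

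Functionals of Onsager type have been derived in mean-field and Kac limits for soft interactions \cite{BG,EG}. Orientational order caused by hard cores is known with finitely many orientations, for rods on $\mathbb Z^2$ \cite{DG,He} and for plates in $\mathbb R^3$ \cite{DGJ}. With continuous orientations it is known for attractive models that are reflection positive, in which rotations act as an internal symmetry \cite{AZ}. Giuliani \cite{Gi} singles out the case of genuine rotational invariance as the most important open problem in the subject, and we know of no solution for hard rods.

This paper gives one. We show that for large $z$ and small, fixed $\varepsilon>0$, every translation-ergodic Gibbs measure $\mu$ of the infinite gas has Q-tensor
\begin{equation}
Q_\mu=S_\varepsilon\Big(n\otimes n-\frac13I\Big),\qquad n\in\mathbb S^2,
\end{equation}
where $S_\varepsilon>0$ does not depend on $\mu$ and is within $C\varepsilon^{1/3}$ of Onsager's value (Theorem \ref{theoremMain}).

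As in \cite{Ta}, we first fix an order parameter so that what remains is convex. Here this must be done locally in space, and then repeated at every length scale. The renormalisation scheme follows ideas of Balaban's work on low-temperature spin systems \cite{Ba1,Ba2}, namely Gaussian block averaging and expansion about a background field. The polymer norms are in the style of Brydges and Yau \cite{BY}, and the treatment of blocks one colour at a time is in the style of Olivieri and Picco \cite{OP}. The spectral gap criterion at the first scale comes from \cite{BCDP,KKO}, and was recently shown to imply decay of correlations in \cite{Go}. Balaban's theorems do not apply to rods. Our symmetry moves the points of space, so any division into blocks destroys it, and we must recover it at each scale by a separate argument.

The paper is arranged as follows. Section \ref{secModel} defines the model and a non-degeneracy condition on the minimisers of $\cF$, which holds for all large $z$ (Proposition \ref{propRegular}). Section \ref{secFields} introduces the coarse-grained fields and a class of admissible densities. In Section \ref{secFirst} we show that the finest field has an admissible density (Proposition \ref{propFirst}). In Section \ref{secStep} we show that admissibility passes from one scale to the next (Theorem \ref{theoremStep}), with rotational invariance entering in Proposition \ref{propRotation}. Long-range order is deduced in Section \ref{secOrder}.

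\section{The model and the minimisers of Onsager's functional}\label{secModel}
\begin{definition}[Rods and Gibbs measures]
A rod is a pair $(y,p)\in\mathbb R^3\times\mathbb S^2$, with axis $\{y+tp:|t|\le\frac12\}$. Two rods overlap if their axes are at distance less than $\varepsilon$. A Gibbs measure is a law on non-overlapping configurations such that, given the rods centred outside a bounded set, those inside form a Poisson process of intensity $Nz\,dy\,dp$ conditioned on the absence of overlaps. A translation-invariant Gibbs measure $\mu$ has an intensity $Nf_\mu(p)\,dy\,dp$, and we put
\begin{equation}
\rho_\mu=\int f_\mu\,dp,\qquad Q_\mu=\frac1{\rho_\mu}\int\Big(p\otimes p-\frac13I\Big)f_\mu\,dp .
\end{equation}
\end{definition}
We use the standard facts that translation-invariant Gibbs measures exist, that they are mixtures of translation-ergodic Gibbs measures, and that Gibbs measures are dominated by the Poisson process \cite{Ru,De}.

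Minimisers of $\cF$ over $f\ge0$ exist and satisfy $f=z\exp(-\cK f)$. They are even, and they are smooth because $\cK$ gains a derivative and commutes with rotations.

\begin{definition}
We call $z$ \emph{regular} if the minimisers of $\cF$ are exactly the functions $f_n(p)=F((p\cdot n)^2)$, $n\in\mathbb S^2$, for one non-constant $F$, and the second variation $k\mapsto\int k^2/f_n+k\cK k$ has a two-dimensional kernel. We write $\rho_0$ and $S_0$ for the density and scalar order parameter of $f_n$.
\end{definition}

\begin{proposition}\label{propRegular}
Every sufficiently large $z$ is regular, and $S_0\to1$ as $z\to\infty$.
\end{proposition}
The proof is in Appendix \ref{appRegular}. From now on $z$ lies in a fixed compact set $\mathcal I$ of regular values. Our compactness arguments can be run along convergent sequences in $\mathcal I$, so all constants are uniform on $\mathcal I$.

\begin{lemma}\label{lemmaProfile}
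We have $|F'|\ge c>0$ on $[0,1]$, and so $S_0\neq0$. For each $\bar\lambda$ there is $c>0$ such that $\cF(f)-\min\cF\ge c\min_n\|f-f_n\|_2^2$ whenever $0\le f\le\bar\lambda$.
\end{lemma}
\begin{proof}
Take polar coordinates $(\theta,\phi)$ about $n$ on a hemisphere. Rotating $f_n$ gives the null vector $H(\theta)\cos\phi$, where $H=F'\sin2\theta$. On even functions of this form, $-\cK$ acts by a kernel that is a positive multiple of
\[
\int_0^{\pi/2}\Big(\sqrt{1-(\alpha-\alpha')^2}-\sqrt{1-(\alpha+\alpha')^2}\Big)\cos\phi\,d\phi,\qquad \alpha=\cos\theta\cos\theta',\quad \alpha'=\sin\theta\sin\theta'\cos\phi .
\]
The bracket is at least $2\alpha\alpha'$, so the kernel is at least $c\sin2\theta\sin2\theta'$. If $H$ changed sign, then $|H|\cos\phi$ would make the second variation negative. Thus $H$ has one sign, and the null equation gives $|H|\ge c\sin2\theta$.

Suppose that $\cF(f_j)-\min\cF=o(t_j^2)$, where $t_j=\|f_j-f_n\|_2$ is the distance from $f_j$ to the minimisers. Compactness of $\cK$ and strict convexity of the entropy give $t_j\to0$. We may assume that $k_j=(f_j-f_n)/t_j\rightharpoonup k$, and then $k$ is orthogonal to the kernel. We have
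\[
\cF(f_j)-\min\cF=\int f_j\ln\frac{f_j}{f_n}-f_j+f_n\,dp+\frac{t_j^2}2\int k_j\cK k_j\,dp .
\]
The first integral is at least $ct_j^2$, so $k\ne0$. It is also at least $\frac12t_j^2(\int k^2/f_n-o(1))$, so $k$ lies in the kernel. This is a contradiction.
\end{proof}

\section{Coarse-grained fields and admissible densities}\label{secFields}
\begin{definition}[Parameters and notation]
Fix a large integer $A$, and let $J=A^3$ and $m=2A^6+1$. Given a large number $\beta$, let $K$ be the largest power of two not exceeding $\beta^{1/A^6}$, and let
\begin{equation}
\eta=\beta^{-1/A^5},\quad T=\beta^{1/A^4},\quad \sigma=\frac1{\eta\beta},\quad r=\sqrt{T/\beta},\quad \Lambda=(\ln\beta)^\varkappa,\quad l_1=\lceil\Lambda^3\rceil,\quad l_2=l_1^{20}.
\end{equation}
Let $b$ be the least power of two above $\Lambda^{70}$, and let $\ell=b^2$. We choose first $A$, then the resolution $(s,j_0)$ introduced below, then a large $\varkappa$, and finally a small $\varepsilon$.

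Constants $c,C$ are independent of $\varkappa$, $\varepsilon$, the scale and the volume. The exponent in $K^C$ is always an absolute constant, independent of $A$ as well, so that $K^C\ll\eta^{-1}\ll T$. We write $X\lesssim Y$ if $X\le(\ln\beta)^{C'}Y$, where $C'$ may also depend on $\varkappa$. A quantity is \emph{negligible} if it is smaller than every power of $1/\beta$.

Lattice distances and norms of fields are supremum norms, and $|D^jf|$ is the corresponding multilinear norm. We write $f=O_t(X)$ if $|D^jf|\lesssim Xt^{-j}$ for each $j\ge0$. We fix a smooth non-increasing $\Theta$ with $\Theta=1$ on $(-\infty,1]$ and $\Theta=0$ on $[2,\infty)$.
\end{definition}
By \emph{interpolation} we mean the Landau--Kolmogorov inequalities, applied along lines. For example, if $f=O_t(1)$ and $|f|\le\delta\le1$ on a ball of radius $t$, then $f=O_t(\delta^{9/10})$ on a smaller ball. Likewise, a negligible function whose derivatives are each bounded by a power of $\beta$ has negligible derivatives.

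\begin{definition}[Labels and fields]
Let $\omega$ be the density of a sum of $m$ independent uniform points of $[-\frac12,\frac12]^3$, which is a B-spline. Let $o_1,\dots,o_6$ be unit vectors along the axes through the vertices of an icosahedron. For $i\in\{1,\dots,6\}^{j_0}$ put
\[
\phi_i(p)=\prod_{j=1}^{j_0}\tfrac12(p\cdot o_{i_j})^2,\qquad \alpha_i=\int\phi_i\,dp .
\]
The $\phi_i$ sum to $1$, and they span the even polynomials of degree at most $2j_0$ on $\mathbb S^2$. Let $1/s$ be a large integer. Independently, each rod $(y,p)$ is given the label $(x,i)$, where $x\in(\mathbb Z+\frac12)^3$, with probability $\omega(y/s-x)\phi_i(p)$. Let $n_{x,i}$ be the number of rods with this label.

Let $E$ be the space of vectors $(Y_i)$ with $|Y|^2=\sum\alpha_iY_i^2$. Put $\beta_0=Ns^3$, $L_0=s$, $\beta_{k+1}=K\beta_k$ and $L_{k+1}=KL_k$, with $K=K(\beta_k)$. The $E$-valued fields $Y^k$ are defined by
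\begin{equation}
Y^0_{x,i}=\frac{n_{x,i}}{\beta_0\alpha_i}+\beta_0^{-1/2}w^0_{x,i},\qquad Y^{k+1}=\cA Y^k+\beta_{k+1}^{-1/2}w^{k+1}.
\end{equation}
Here the $w^k_x$ are independent standard Gaussians in $E$. For $a\in(\mathbb Z+\frac12)^3$, $(\cA Y)_a$ is the expected value of $Y$ at $Ka$ plus a sum of $m$ independent uniform points of $\{\pm\frac12,\dots,\pm\frac{K-1}2\}^3$.
\end{definition}
Until Section \ref{secOrder} the rods are distributed according to the Gibbs measure on a torus of side $2^js$. We fix the number of scales and then take $j$ as large as needed. The lattice at the current scale is denoted by $\TT$.

Let $\Phi(p)=(\phi_i(p)/\alpha_i)_i\in E$. There is a linear action of $\mathrm{SO}(3)$ on $E$ with $\Phi(Rp)=R\Phi(p)$, and a linear map $\mathsf Q$ with $\mathsf Q\Phi(p)=p\otimes p$. By the refinement relation for B-splines, the mean of $Y^k_x$ given the unlabelled rods is
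\begin{equation}
X^k_x=\frac1{NL_k^3}\sum_{(y,p)}\omega(y/L_k-x)\Phi(p).
\end{equation}

\begin{lemma}\label{lemmaNoise}
If $\mathcal N$ is the number of rods, then $\EE\exp\big(\beta_k^{1/2}\sum_x|Y^k_x-X^k_x|+\mathcal N/(NL_k^3)\big)\le \ee^{C|\TT|}$.
\end{lemma}
\begin{proof}
After summing over signs it suffices to treat $\sum_x t_x\cdot(Y^k_x-X^k_x)$ with $|t_x|\le C\beta_k^{1/2}$. As $\cA$ has norm at most $K^{-3/2}$ on $\ell^2$, the Gaussian part of $Y^k$ has covariance at most $2/\beta_k$. The labels contribute one centred term per rod, of size at most $C\beta_k^{1/2}/(NL_k^3)$. Since $\beta_k\le NL_k^3$, the exponential moment given the rods is at most $\exp(C|\TT|+C\mathcal N/(NL_k^3))$. Poisson domination completes the proof.
\end{proof}

A high density of rods costs only about a linear amount of free energy, and we change variables to make this cost quadratic. Let $z_1=2+2\ee^2\max\mathcal I$. Fix a smooth odd $\varphi$ with $\varphi'\ge1$, such that $\varphi(t)=t$ for $|t|\le z_1+2$ and $\varphi(t)=t^2$ for large $t$. We write $Y^k=\varphi(u^k)$, with $\varphi$ applied to each coordinate.

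\begin{definition}[Orbits, energies and polymers]
Let $e_0(n)=\int\Phi f_n\,dp$ and $M_0=\{e_0(n):n\in\mathbb S^2\}$. By Lemma \ref{lemmaProfile}, this is an embedded projective plane. An \emph{orbit} $M$ will mean the orbit of a point close to $e_0(n)$ with the same stabiliser. Its points are identified with constant fields. Let $\Pi$ be the nearest-point projection onto $M$. Let $d:E\to\mathbb R$ be smooth, equal to $\dist(\cdot,M)^2$ near $M$ and within a factor $2$ of it everywhere, with bounded derivatives of each order $j\ge2$. Define
\begin{equation}
g^l_x(u)=\avg|u_{x'}-u_{x''}|^2,\qquad \cE^l_x(u)=d(u_x)+g^l_x(u),
\end{equation}
where the average is over nearest-neighbour pairs within distance $l$ of $x$. Note that $\sum_xg_x^l$ is independent of $l$.

\emph{Blocks} are the cubes of side $b$ centred on $b\mathbb Z^3$. They have eight ordered \emph{colours}, given by their position modulo $2b$. For a block $B$, let $B^+$ consist of the $21^3$ nearest blocks. A \emph{polymer} $X$ is a non-empty connected set of blocks, and $|X|$ is their number. At a field $u$ put
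\begin{equation}
\|f\|=\sum_{j=0}^J\frac{r^j}{j!}|D^jf(u)|,\qquad G(X)=\exp\Big(T^{1/2}\sum_{x\in X}\big(r^{-2}\cE^1_x(u)-1\big)_+\Big).
\end{equation}
This norm is submultiplicative.
\end{definition}

\begin{definition}[Admissibility]\label{defAdmissible}
A probability density on $E^\TT$ is \emph{$(\beta,M)$-admissible} if it is proportional to
\begin{equation}
\exp\Big(-\beta\sum_xv_x(u)\Big)\,\Xi(u),\qquad \Xi=\sum_{\{X_j\}\text{ disjoint}}\ \prod_j\cW(X_j),
\end{equation}
with the following properties. The function $v_x$ depends on $u$ within distance $\ell$ of $x$, and $\cW(X)$ depends on $u$ in $X$. Both families are $C^J$, and are covariant under translations by $2b\mathbb Z^3$ and under $x\mapsto-x$. Moreover:
\begin{enumerate}
\item[(A1)] $v_x\ge\Lambda^{-1}\cE^\ell_x-\sigma$ everywhere, and $v_x(e)\le\sigma$ for $e\in M$.
\item[(A2)] $|D^jv_x|\le Kr^{2-j}$ everywhere, for $2\le j\le J$.
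\item[(A3)] For $e\in M$, $|u-e|\le r$ and $3\le j\le J$, we have $|D^jv_x(u)|\le\eta r^{2-j}$. Also $|\frac12D^2v_x(e)-q_x|\le\eta$ for some quadratic forms $q_x$ of range $\ell$, depending on $e$ and covariant under all lattice translations and $x\mapsto-x$. These satisfy $|q_x|\le\ell$, and $q_x(\psi)\le\Lambda|\mathsf F|^2$ for the affine fields $\psi_{x'}=\mathsf F(x'-x)$.
\item[(A4)] $\|\cW(X)\|\le\eta^{|X|}G(X)$ at every $u$.
\end{enumerate}
\end{definition}

We use the cluster expansion \cite{KP} in the following form. Suppose that $\|\cW(X)\|\le t^{|X|}$ with $t$ small. Then the polymer sum restricted to any set $\mathcal U$ of blocks equals $\exp\sum_{X\subset\mathcal U}\Omega(X)$. Here $X$ runs over polymers, $\Omega(X)$ is determined by the weights of the polymers inside $X$, and $\|\Omega(X)\|\le(Ct)^{|X|}$. Polymer sums will be produced as follows.

\begin{lemma}\label{lemmaGrouping}
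Consider objects $o$, each with a polymer $X_o$ as its support and with a size $\epsilon_o\ge0$. For each set $\mathcal O$ of objects, let $\cW(\mathcal O)$ be a function of the field in $X=\bigcup_{o\in\mathcal O}X_o$, with $\cW(\emptyset)=1$. Suppose that $\cW$ is multiplicative over sets with disjoint supports, and that
\[
\|\cW(\mathcal O)\|\le C^{|X|}G(X)\prod_{o\in\mathcal O}\epsilon_o,\qquad \sum_{o:\,X_o\ni B}\epsilon_o\eta^{-2|X_o|}\le1\quad\text{for every block }B.
\]
Then $\sum_{\mathcal O}\cW(\mathcal O)$ is a polymer sum satisfying (A4).
\end{lemma}
\begin{proof}
Let $\cW(X)$ be the sum over those $\mathcal O$ whose supports have union $X$ and are connected through overlaps. Its norm is at most $(C\eta^2)^{|X|}G(X)\prod_{X_o\subset X}(1+\epsilon_o\eta^{-2|X_o|})\le(C\ee\eta^2)^{|X|}G(X)$.
\end{proof}

\section{The first scale}\label{secFirst}
In this section $\beta=\beta_0$ and $M=M_0$. Labelled rods $\xi=(y,p,x,i)$ carry the measure $\omega(y/s-x)\phi_i(p)\,dy\,dp$, so the rods with label $(x,i)$ have measure $s^3\alpha_i$. Let $P$ be the orthogonal projection onto functions of the label. Let $\langle\cdot\rangle_{y,p}$ be the mean over labelled rods of direction $p$ whose axes pass through $y$, and write $\rho^*(y,p)=\langle\rho\rangle_{y,p}$. Define the symmetric operators $\cK_0,V_0$ and the kernel $V$ by
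\begin{equation}
\langle\rho,\cK_0\rho\rangle=\iint\rho^*\cK\rho^*\,dp\,dy,\qquad V_0=\cK_0+P,\qquad 1-\frac{V(\xi,\xi')}N=1_{\text{no overlap}}\,\ee^{-P(\xi,\xi')/N}.
\end{equation}
An \emph{activity} is a function $\lambda(\xi)$ of bounded support with $0\le\lambda\le\bar\lambda:=z_1\ee^{z_1+2}$. Its partition function is
\begin{equation}
Z(\lambda)=\sum_{j\ge0}\frac{N^j}{j!}\int\prod_{t\le j}\lambda(\xi_t)\prod_{t<t'}\Big(1-\frac{V(\xi_t,\xi_{t'})}N\Big)\,d\xi_1\cdots d\xi_j .
\end{equation}
Conditioning the rods on a bounded $Y^0$ produces a gas of this form. The extra repulsion $P$ makes the problem convex.

\begin{lemma}\label{lemmaKernel}
We can choose $s<1/(100m)$, $j_0$ and $\gamma>0$, with $j_0$ arbitrarily large, so that the following hold for small $\varepsilon$.
\begin{enumerate}
\item $\|V-V_0\|_{L^2\to L^2}\le C/N$.
\item The kernel of the operator $V^3$ is at most $C\ln N$, and $V_0^3$ is bounded from $L^2$ to $L^\infty$.
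\item If $\ln\varpi$ is a $\gamma$-Lipschitz function of $x$, then $\langle f,V\varpi^2f\rangle\ge-\frac1{2\bar\lambda}\|\varpi f\|_2^2$, and the same holds for $V_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cK_\varepsilon=N1_{\text{overlap}}$. Since $P$ has a bounded kernel, $0\le V\le\cK_\varepsilon+P$ pointwise and $\|V-\cK_\varepsilon-P\|\le C/N$. For fixed $p,p'$, the relative positions of overlapping rods form a slab of thickness $2\varepsilon$ over a parallelogram of area $|p\times p'|$, together with a rim of volume $O(\varepsilon^2)$. The rim contributes $O(\varepsilon)$ to the norm. After a Fourier transform in $y$, the kernel of $\cK_0$ is
\[
|p\times p'|\sinc(k\cdot p/2)\sinc(k\cdot p'/2),
\]
which has Hilbert--Schmidt norm at most $\min(1,C/|k|)$. The slab gives the same kernel multiplied by $1+O(\varepsilon|k|)$. This proves (1).

Let $\varrho$ be the normalised indicator of a ball of radius $3\varepsilon$. Then $\cK_\varepsilon(\xi,\xi')\le C\iint\varrho(y+tp-y'-t'p')\,dt\,dt'$. Integrating over an intermediate rod convolves this with the density of $(t-t')p$, which is at most $C|y|^{-2}1_{|y|\le1}$. Two such convolutions give at most $C/|y|$. Therefore
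\[
\cK_\varepsilon^3(\xi,\xi')\le C\iint\frac{dt\,dt'}{|y+tp-y'-t'p'|+\varepsilon}\le C\ln N .
\]
The same bound with $\varepsilon=0$ holds for $\cK_0^3$, and $1/|y|$ is locally square integrable. Products containing $P$ have bounded kernels of bounded range, so (2) follows.

The Fourier formula also shows that $\cK_0$ is a norm limit of translation-invariant operators with smooth kernels of bounded range, even in $p$. The label determines $y$ to within $ms$. By the law of large numbers it determines $\pm p$ with a mean square error that vanishes as $j_0\to\infty$. Hence $\|(1-P)\cK_0\|\to0$ as $s\to0$ and $j_0\to\infty$. Since $\|\cK_0\|\le1$, we have $V_0\ge-2\|(1-P)\cK_0\|$, which we make at least $-1/(4\bar\lambda)$. Conjugation by $\varpi$ changes $V$ and $V_0$ by $O(\gamma)$, giving (3).
\end{proof}

For a function $f$ of the configuration, let $\nabla_\xi f$ be its increment when $\xi$ is added. Let $\iota(\xi)=\prod_{\xi'}(1-V(\xi,\xi')/N)$, where the product is over the rods present. For random functions $\alpha(\xi)$ we use the norm $\|\alpha\|_\lambda^2=\EE\int N\lambda\iota\,\alpha^2\,d\xi$. The next lemma is a weighted form of the criterion in \cite{BCDP,KKO}.

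\begin{lemma}\label{lemmaCovariance}
For every activity, and for $\varpi$ as above, $|\mathrm{Cov}(f,f')|\le2\|\varpi\nabla f\|_\lambda\|\varpi^{-1}\nabla f'\|_\lambda$.
\end{lemma}
\begin{proof}
The number of rods is bounded, so all operators below are bounded. Put $\mathsf c=N\lambda\iota$. The adjoint $\nabla^*\alpha$ is the sum of $\alpha(\xi)$ over the rods present, each evaluated with that rod removed, minus $\int\mathsf c\alpha$. Multiplying out, and converting sums over rods into integrals against $\mathsf c$, we obtain
\[
\EE[\nabla^*\alpha\,\nabla^*\alpha']=\EE\int\mathsf c\,\alpha\alpha'+\EE\iint\mathsf c(\xi)\mathsf c(\xi')\Big[\frac VN\alpha(\xi)\alpha'(\xi')+\Big(1-\frac VN\Big)\nabla_{\xi'}\alpha(\xi)\nabla_\xi\alpha'(\xi')\Big].
\]
Take $\alpha=\nabla h$ and $\alpha'=\varpi^2\nabla h$. The last term is then non-negative. By Lemma \ref{lemmaKernel}(3) and $\mathsf c\le N\bar\lambda$, the right-hand side is at least $\frac12\|\varpi\nabla h\|_\lambda^2$. For $\varpi=1$ this gives a spectral gap, so $\nabla^*\nabla h=f-\EE f$ has a solution. For general $\varpi$ it then gives $\|\varpi\nabla h\|_\lambda\le2\|\varpi\nabla f\|_\lambda$. The covariance is the inner product of $\nabla h$ with $\nabla f'$.
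\end{proof}

The mean-field functional $\mathcal J_\lambda(\rho)=\int\rho\ln(\rho/\lambda)-\rho+\frac12\rho V_0\rho$ is strictly convex on $0\le\rho\le\lambda$. Its minimiser satisfies $\bar\rho_\lambda=\lambda\exp(-V_0\bar\rho_\lambda)$. We put $\mathcal R(\lambda)=\ln Z(\lambda)+N\mathcal J_\lambda(\bar\rho_\lambda)$.

\begin{proposition}\label{propMeanField}
Let $\lambda=\lambda_0\exp(Y_{x,i})$, where $|Y_{x,i}|\le z_1+1$ and $0\le\lambda_0\le z$ is supported in a cube of side $3b$. As functions of $Y$,
\[
|\mathcal R|\lesssim1,\qquad |D^j\mathcal R|\lesssim N^{(j-1)/2+1/10}\quad(j\ge1),\qquad \ln(\bar\rho_\lambda/\lambda)=O_1(1)\ \text{in }L^\infty .
\]
\end{proposition}
\begin{proof}
Fix $\xi$, and put $\lambda_t=\lambda(1-tV(\xi,\cdot)/N)$ and $f=\int V(\xi,\xi')\lambda(\xi')\iota(\xi')\,d\xi'$. The intensity of the gas is $N\rho$, where $\rho(\xi)=\lambda(\xi)Z(\lambda_1)/Z(\lambda)$. Direct differentiation gives
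\[
\frac d{dt}\ln Z(\lambda_t)=-\EE_tf,\qquad \Big|\frac{d^2}{dt^2}\ln Z(\lambda_t)\Big|\le\mathrm{Var}_tf+\frac CNV^3(\xi,\xi).
\]
Since $|\nabla_{\xi'}f|\le CV^2(\xi,\xi')/N$, Lemma \ref{lemmaCovariance} bounds the variance by $CV^4(\xi,\xi)/N$. Lemma \ref{lemmaKernel} now gives
\[
\ln(\rho/\lambda)=-V\rho+O(N^{-1}\ln N).
\]
Subtract the equation for $\bar\rho_\lambda$, multiply by $\rho-\bar\rho_\lambda$ and integrate. Parts (1) and (3) of Lemma \ref{lemmaKernel} yield $\|\rho-\bar\rho_\lambda\|_2\lesssim1/N$, which says that $|D\mathcal R|\lesssim1$. For the activity $t\lambda$ with $t\le1$, the same argument gives the bound $t/N$. Integrating in $t$, we obtain $|\mathcal R|\lesssim1$.

Higher derivatives of $\ln Z$ are cumulants of the counts $n_{x,i}$. Applying Lemma \ref{lemmaCovariance} inductively to powers of the centred counts shows that their $j$-th moments are $\lesssim N^{j/2}$.

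The linearised mean-field operator is $1+\mathcal X$, where $\mathcal X=V_0\bar\rho_\lambda$. It is invertible on $L^2$ by Lemma \ref{lemmaKernel}(3). The identity $(1+\mathcal X)^{-1}=1-\mathcal X+\mathcal X^2-\mathcal X^3(1+\mathcal X)^{-1}$ shows that its inverse on $L^\infty$ is $\lesssim1$. Implicit differentiation proves the last claim. Hence $|D^j\mathcal R|\lesssim N^{j/2}$ for all $j\ge2$. These bounds hold for $|Y_{x,i}|\le z_1+2$, and interpolation with $|D\mathcal R|\lesssim1$ finishes the proof.
\end{proof}

We next split $\mathcal J_\lambda=\sum_x\mathcal J_{\lambda,x}$ into local terms. Define
\begin{equation}
\begin{split}
\cF_y(\rho)&=\cF(\rho^*(y,\cdot))+\int\Big\langle\rho\ln\frac\rho{\rho^*(y,p)}\Big\rangle_{y,p}dp,\\
\mathcal J_{\lambda,x}(\rho)&=s^3\avg_{|y-sx|_\infty\le1}\cF_y(\rho)+\avg_{|x'-x|\le1}\int_{\text{site }x'}\rho\Big(\ln\frac z\lambda+\frac12P\rho\Big).
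\end{split}
\end{equation}
Let $\lambda^x$ be the restriction of $\lambda$ to the sites within distance $l_1$ of $x$. Let $\mathcal R_x(\lambda)$ be the mean of $\mathcal R(\lambda^x1_{\le x})-\mathcal R(\lambda^x1_{<x})$ over the lexicographic order and its reverse. Put $\Psi_x(\lambda)=\mathcal R_x(\lambda)-N\mathcal J_{\lambda,x}(\bar\rho_{\lambda^x})$.

\begin{lemma}\label{lemmaLocal}
For activities supported in a cube of side $3b$, the difference $\ln Z(\lambda)-\sum_x\Psi_x(\lambda)$ is negligible.
\end{lemma}
\begin{proof}
The difference would vanish if $\lambda^x$ were replaced by $\lambda$, so we estimate the effect of this replacement. Take $\varpi=\ee^{-\gamma|\cdot-x|}$ and $\delta=\bar\rho_\lambda-\bar\rho_{\lambda^x}$. The function $\delta^2/\bar\lambda+\delta V_0\delta$ is non-positive where the activities agree, and bounded elsewhere. Integrating it against $\varpi^2$ shows that $\|\varpi\delta\|_2\le C\ee^{-cl_1}$. This holds for every activity, and disposes of the mean-field terms.

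Now multiply the activity by $t$ at the site $x$, and by $t'$ beyond distance $l_1$. Then $tt'\partial_t\partial_{t'}\ln Z$ is the covariance of the two counts. By Lemma \ref{lemmaCovariance} it is $\lesssim N\sqrt{tt'}\,\ee^{-\gamma l_1}$, and we integrate over $t,t'\in(0,1)$.
\end{proof}

When $\lambda=z\ee^Y$, the quantity $s^{-3}\mathcal J_{\lambda,x}(\rho)+\frac12\avg_{|x'-x|\le1}|Y_{x'}|^2-\min\cF$ equals
\begin{equation}
\mathcal S_x(\rho,Y)=\avg_{|y-sx|_\infty\le1}\big(\cF_y(\rho)-\min\cF\big)+\frac12\avg_{|x'-x|\le1}|Y_{x'}-(P\rho)_{x'}|^2\ \ge0 .
\end{equation}
This controls every local distortion of the director except double twist. To control that one we add a saddle-splay term. With $\mathsf Q=\mathsf Q(Y)$ and central differences $\partial_i$, let
\[
\mathcal T_x=\sum_{i,j,k=1}^3\partial_i\mathsf Q_{ik}\,\partial_j\mathsf Q_{jk}-\partial_i\mathsf Q_{jk}\,\partial_j\mathsf Q_{ik}.
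\]
Summation by parts gives $\sum_x\mathcal T_x=0$.

\begin{lemma}\label{lemmaElastic}
There are $\kappa_0,c>0$ such that $\mathcal S_x(\rho,Y)+\kappa_0\mathcal T_x(Y)\ge c\,\cE^1_x(Y)$ whenever $0\le\rho\le\bar\lambda$ and all $|Y_{x',i}|\le z_1+1$.
\end{lemma}
\begin{proof}
As $|\mathcal T_x|\le C\cE_x^1$, it suffices to show that every sequence with $\mathcal S_x=o(\cE^1_x)$ has a subsequence on which $\mathcal T_x\ge c\,\cE_x^1$. Put the origin at $sx$. By Lemma \ref{lemmaProfile} and uniform convexity of the entropy, there is a measurable $n(y)$ with
\begin{equation}\label{eqNearProfile}
\int_{|y|\le1}\int\big\langle|\rho-f_{n(y)}(p)|^2\big\rangle_{y,p}\,dp\,dy\le C\mathcal S_x .
\end{equation}
Let $\mathsf N=n\otimes n$, and let $\mathbb B$ be the ball of radius $\frac14$. Comparing two points on the same rod, and using $|F'|\ge c$, gives
\begin{equation}\label{eqKilling}
\iint_{\mathbb B^2}\big|(y-y')\cdot(\mathsf N(y)-\mathsf N(y'))(y-y')\big|^2\,dy\,dy'\le C\mathcal S_x .
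\end{equation}
The quadratic part of a polynomial of degree two can be recovered by integrating it against a fixed bounded kernel $\mathsf k$. Thus $\mathsf N(y)=\int_{\mathbb B}\mathsf k(y')\,(y-y')\cdot\mathsf N(y)(y-y')\,dy'$. Replacing $\mathsf N(y)$ by $\mathsf N(y')$ inside the integral gives a polynomial $\mathsf P$ of degree two with $\|\mathsf N-\mathsf P\|_2^2\le C\mathcal S_x$. As these polynomials form a finite-dimensional space, we may assume that the left-hand side of \eqref{eqKilling} vanishes for $\mathsf P$. Extend $F$ to a $C^1$ Lipschitz function. Then \eqref{eqNearProfile} gives, for $|x'-x|\le1$,
\begin{equation}\label{eqYP}
Y_{x'}=s^{-3}\iint\omega(y/s-x')\Phi(p)F(p\cdot\mathsf P(y)p)\,dp\,dy+O(\mathcal S_x^{1/2}).
\end{equation}

A polynomial that is a projection on $\mathbb B$ has constant norm everywhere, and so is constant. Hence the distance $t$ from $\mathsf P$ to the nearest constant $n\otimes n$ tends to zero, and by rotating $n$ along the sequence we may follow it to a limit. By \eqref{eqYP}, $\cE_x^1\le C(t^2+\mathcal S_x)$, so $\mathcal S_x=o(t^2)$. A subsequence of $(\mathsf P-n\otimes n)/t$ therefore converges to $n\otimes w+w\otimes n$, where $w(y)\perp n$ is non-zero and has mean zero. The vanishing of \eqref{eqKilling} forces $(y-y')\cdot(w(y)-w(y'))=0$, so $w$ is a multiple of $n\times y$. For $w=n\times y$ the first term of $\mathcal T_x$ vanishes, and $-\sum\partial_iw_j\partial_jw_i=2$. By \eqref{eqYP} and $S_0\ne0$, the ratio $\mathcal T_x/t^2$ has a positive limit.
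\end{proof}

\begin{proposition}\label{propFirst}
The density of $u^0$ is $(\beta_0,M_0)$-admissible.
\end{proposition}
\begin{proof}
\emph{Truncation.} Let $t\mapsto\hat t$ be smooth and odd, equal to $t$ on $[0,z_1]$, between $z_1$ and $\min(t,z_1+1)$ for $t\ge z_1$, and constant for $t\ge z_1+2$. Write $\rho_{x,i}=n_{x,i}/(\beta\alpha_i)$, and put
\[
\lambda=z\exp\Big(\hat Y_{x,i}-\frac1{2\beta\alpha_i}\Big),\qquad \pi(Y)=\frac12|\hat Y|^2+\sum_i\alpha_i|Y_i-\hat Y_i| .
\]
The density of $Y^0$ is proportional to $\ee^{-\beta\sum_x\pi(Y_x)}Z(\lambda)\,\EE_\lambda\prod_{x,i}t_{x,i}$, where
\[
t_{x,i}=\exp\Big(\beta\alpha_i\Big[\tfrac12(\hat Y_{x,i}-\rho_{x,i})^2-\tfrac12(Y_{x,i}-\rho_{x,i})^2+|Y_{x,i}-\hat Y_{x,i}|\Big]\Big).
\]
We claim that $t_{x,i}$ has mean at most $1$ given the rods with other labels. Weight the rods with this label by $\exp(-\frac12\beta\alpha_i(t-\rho_{x,i})^2)$. The logarithm of their partition function has $t$-derivative $\beta\alpha_i(\EE\rho_{x,i}-t)$, which is at least $\beta\alpha_i$ for $t\le-1$. For $t\ge z_1$, the ratio of successive probabilities of the count is at most $z\ee^2/(t-2)\le\frac12$ once $\rho_{x,i}\ge t-2$. So $\EE\rho_{x,i}\le t-1$, and the claim follows by integrating from $\hat Y_{x,i}$ to $Y_{x,i}$. Consequently every product of distinct $t_{x,i}$ has mean at most $1$.

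\emph{The local terms.} Define
\[
v_x=\avg_{|x'-x|\le1}\pi(Y_{x'})-\frac{\Psi_x(\lambda)}\beta-\min\cF+\kappa_0\mathcal T_x(\hat Y)-\frac1\beta\sum_i\ln\varphi'(u_{x,i}).
\]
By Proposition \ref{propMeanField}, the shift by $1/(2\beta\alpha_i)$ changes the mean-field terms by $O_1(1/N)$. Also $|\mathcal R_x|/\beta\ll\sigma$, and
\[
r^{j-2}|D^j\mathcal R_x|/\beta\lesssim T^{J/2}N^{-2/5}\ll\eta\qquad(2\le j\le J).
\]
All other terms have derivatives $\lesssim1$ of each order $j\ge2$. This proves (A2) and the first part of (A3). The lower bound in (A1) follows from Lemma \ref{lemmaElastic} and $|u_{x,i}-\hat Y_{x,i}|^2\le C|Y_{x,i}-\hat Y_{x,i}|$.

At $Y=e_0(n)$, the function $f_n$ solves the mean-field equation and $\mathcal S_x(f_n,Y)=0$. The weighted estimate in Lemma \ref{lemmaLocal} then gives the upper bound in (A1). The response $\dot\rho$ to a variation $\psi$ of $Y$ solves $(1/\bar\rho+V_0)\dot\rho=\psi$, so $\|\varpi\dot\rho\|_2\le C\|\varpi\psi\|_2$. The first variation of $\mathcal S_x$ vanishes at its minimum. Hence, up to the small terms above,
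\[
|D^2v_x(e)[\psi,\psi]|\le C\sum_{x'}\ee^{-\gamma|x'-x|}|\psi_{x'}|^2 .
\]
Thus (A3) holds with $q_x=\frac12D^2v_x(e)$.

\emph{The polymers.} We sample the rods block by block, in decreasing order of colour. Let $\lambda^{(j)}$ be the restriction of $\lambda$ to the colours at most $j$, multiplied by the factor $\iota$ of the rods of higher colours. For a block $B$ of colour $j$, let $\lambda_B^+$ and $\lambda_B^-$ be the restrictions of $\lambda^{(j)}$ and $\lambda^{(j-1)}$ to the $b/2$-neighbourhood of $B$. We sample the rods in $B$ from their marginal $\Gamma_B$ in the gas with activity $\lambda_B^+$. The weight of a configuration in $Z(\lambda)$ is then
\[
\prod_B\Gamma_B\,Z(\lambda_B^+)/Z(\lambda_B^-).
\]
By Lemma \ref{lemmaLocal}, the logarithm of each ratio is the sum of $\Psi_x(\lambda^{(j)})-\Psi_x(\lambda^{(j-1)})$ over the sites within $b/4$ of $B$, plus a negligible local term $\epsilon_B$. These sums telescope over the colours. The weight is therefore
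\begin{equation}\label{eqNetwork}
\exp\Big(\sum_x\Psi_x(\lambda)\Big)\prod_B\Gamma_B\,\ee^{\epsilon_B}.
\end{equation}
It follows that $\Xi=\EE_\Gamma\prod_B(1+f_B)$, where $f_B=\ee^{\epsilon_B}t_B-1$ and $t_B=\prod_{x\in B}\prod_it_{x,i}$.

Expand the product, treating blocks as objects with supports $B^+$. There are only eight colours, so under $\Gamma$ factors with disjoint supports are independent, and their law depends only on the field in those supports. Apply \eqref{eqNetwork} to the activity restricted to $\bigcup_{B\in\mathcal O}B^+$. Together with the claim above, this gives $\EE_\Gamma\prod_{B\in\mathcal O}t_B\le \ee^{|\mathcal O|}$.

A block holds at most $N^4$ rods. Hence $\|\Gamma_B\|\le N^C\Gamma_B$ and $\|t_B\|\le(N(1+|u|))^Ct_B$. Either $t_B=1$ near $u$, or $G(B)\ge\exp(\beta^{1/2}(1+|u|^2))$, where $|u|$ is the maximum over $B$. In both cases $\|f_B\|\le\epsilon\,G(B)(1+t_B)$ with $\epsilon$ negligible. Lemma \ref{lemmaGrouping} now applies with sizes $N^C\epsilon$.
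\end{proof}

\section{Passing from one scale to the next}\label{secStep}
Suppose that $u=u^k$ has a $(\beta,M)$-admissible density. Primes on fields and parameters refer to the next scale, so $u'=u^{k+1}$ and $\beta'=K\beta$. New sites are denoted by $a$, and each corresponds to a \emph{cell} of $K^3$ old sites. Put
\[
r_1=K^{-1/8}r,\qquad \tau=\Lambda r'.
\]
Then $\tau\lesssim K^{-0.49}r$. This gain reflects the growth of $\beta$ with the scale, and it is where we use that the dimension exceeds two.

\subsection{Preparation}
We first move the small polymers into the exponent, and then smooth the exponent as in a Nash--Moser iteration.

Split $\cW(X)=\cW^g(X)+\cW^b(X)$, where $\cW^g(X)=\cW(X)\prod_{x\in X}\Theta(2\cE^1_x/r^2)$. Then $\|\cW^g(X)\|\le\eta^{|X|/2}$, so the cluster terms of $\cW^g$ satisfy $\|\Omega(X)\|\le\eta^{|X|/3}$. Since $\cW^b(X)$ vanishes unless some $\cE^1_x\ge r^2/2$,
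\begin{equation}\label{eqBad}
\|\cW^b(X)\|\le \ee^{-T^{1/2}}\eta^{|X|/2}\tilde G(X),\qquad \tilde G(X)=\exp\Big(5T^{1/2}\sum_{x\in X}\big(r^{-2}\cE^1_x-\tfrac14\big)_+\Big).
\end{equation}
Call $X$ \emph{short} if $|X|\le b/2$, and \emph{long} otherwise. Then $\Xi=\exp(\sum_{\text{short}}\Omega(X))\,\tilde\Xi$, where
\begin{equation}\label{eqXiTilde}
\tilde\Xi=\sum_{\mathcal X,\mathcal Y}\ \prod_{X\in\mathcal X}\cW^b(X)\ \exp\Big(-\sum_{\substack{X\text{ short}\\ X\text{ meets }\bigcup\mathcal X}}\Omega(X)\Big)\prod_{X\in\mathcal Y}\big(\ee^{\Omega(X)}-1\big).
\end{equation}
Here $\mathcal X$ is a set of disjoint polymers, which we call \emph{bad}, and $\mathcal Y$ is a set of long polymers that avoid them. For each short $X$ we share $-\Omega(X)/\beta$ equally among the $v_x$ with $x\in X$.

Let $\xi$ be a field of independent coordinates with a smooth, compactly supported density. We replace $v_x(u)$ by
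\[
\sum_{j=1}^J(-1)^{j+1}\binom Jj\,\EE\,v_x(u+jr_1\xi),
\]
keep the name $v_x$, and write $R_x/\beta$ for the part removed. This part is an average of $J$-th differences. By (A2),
\begin{equation}\label{eqRemainder}
r_1^j|D^jR_x|\le CTK^{1-J/8}\le T^{-2}\qquad(0\le j\le J).
\end{equation}
The new $v_x$ is smooth. It satisfies (A1)--(A3) with $\sigma,K,\eta$ multiplied by constants and the radius $r$ halved. Within distance $r/2$ of $e\in M$, it satisfies $|D^jv_x|\lesssim\eta r_1^{2-j}$ for every $j\ge3$.

Given $e\in M$, the superscripts $\parallel$ and $\perp$ denote components tangent and normal to $M$ at $e$.

\begin{lemma}\label{lemmaForm}
The form $q_x(\psi-\psi_x^\parallel)$ differs from $q_x(\psi)$ by $\lesssim\eta|\psi|^2$. It is at least $c\Lambda^{-1}(|\psi_x^\perp|^2+g^\ell_x(\psi))$. The same is true if $\sigma$ is replaced by $K^{10}\sigma$ in (A1).
\end{lemma}
\begin{proof}
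Let $t$ be tangent with $|t|\le r/2$. The constant $e+t$ lies within $Cr^2\le\sigma^{1/2}$ of $M$. By (A1) and (A2),
\begin{equation}\label{eqFlat}
|v_x(e+t)|\le K^C\sigma,\qquad |Dv_x(e+t)|\le K^C\sigma^{1/2}\le T^{-1/3}r_1 .
\end{equation}
Taylor's formula with $|t|=r/2$ gives $|D^2v_x(e)[t,\cdot]|\le C\eta|t|$, which is the first claim. For $|\psi|=r/2$ it gives
\[
q_x(\psi)\ge v_x(e+\psi)-C\eta r^2\ge c\Lambda^{-1}\big(|\psi_x^\perp|^2+g_x^\ell(\psi)\big)-C\eta|\psi|^2 .
\]
When $\psi_x^\parallel=0$ we have $|\psi|^2\lesssim|\psi_x^\perp|^2+g^\ell_x(\psi)$, and the error is absorbed.
\end{proof}
From now on $q_x$ denotes this modified form. Its values on the affine fields in (A3) are unchanged.

\subsection{The background field}
Let $U_a$ be the union of the cells within distance $m$ of $a$. Define
\begin{equation}
\begin{gathered}
\pi_a=\tfrac12|(\cA\varphi(u))_a-\varphi(u'_a)|^2,\qquad h_a=K^2\avg_{x\in U_a}v_x+\avg_{|a'-a|\le1}\pi_{a'},\\
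\|\zeta\|_a^2=\avg_{x\in U_a}\big(|\zeta_x|^2+K^2g^\ell_x(\zeta)\big).
\end{gathered}
\end{equation}
The density of $u'$ is proportional to
\begin{equation}\label{eqNewDensity}
\prod_{a,i}\varphi'(u'_{a,i})\int\exp\Big(-\beta'\sum_ah_a-\sum_xR_x\Big)\,\tilde\Xi\,du .
\end{equation}

\begin{lemma}\label{lemmaPoincare}
Let $\bar u$ be constant, or take values near $M$. For $|a'-a|\le1$,
\[
\|\zeta\|_a^2\le CK^2\avg_{x\in U_a}g^\ell_x(\zeta)+C\big|\cA\big(\varphi(\bar u+\zeta)-\varphi(\bar u)\big)_{a'}\big|^2 .
\]
Consequently, for $\kappa=c/\Lambda$ with $c$ small,
\begin{equation}\label{eqCoercive}
h_a\ge4\kappa\big(\cE^1_a(u')+\|u-u'_a\|_a^2\big)-K^3\sigma .
\end{equation}
\end{lemma}
\begin{proof}
Work with one coordinate. We have $\varphi(\bar u+\zeta)-\varphi(\bar u)=k\zeta$, where $k$ is comparable to $\alpha+|\zeta|$ for a constant $\alpha\ge1$. Let $\bar\zeta$ and $\varsigma$ be the mean and standard deviation of $\zeta$ for the weights of $\cA$ at $a'$, and suppose that $\bar\zeta\ge0$. Then
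\[
\cA(k\zeta)_{a'}\ge c(\alpha\bar\zeta+\bar\zeta^2)-C(\alpha\varsigma+\varsigma^2),
\]
so $\bar\zeta\le C\varsigma+C|\cA(k\zeta)_{a'}|$. The Poincar\'e inequality on the cube $U_a$ proves the first claim. Taking $\bar u=u'_{a'}$ for each $a'$ and using (A1) gives \eqref{eqCoercive}.
\end{proof}

Put $\cQ^e_a(\zeta)=K^2\avg_{U_a}q_x(\zeta)+\frac12\avg_{|a'-a|\le1}|(\cA\zeta)_{a'}|^2$, so that $\cQ_a^e\ge c\Lambda^{-1}\|\cdot\|_a^2$. It is essential that the rate in the next lemma does not involve the range $\ell$.

\begin{lemma}\label{lemmaDecay}
Let $\chi_x=\chi(x/K)$, where $|\nabla\chi|,|\nabla^2\chi|\le\gamma$. Then
\begin{equation}\label{eqCommutator}
K^2\avg_{x\in U_a}q_x\big((\chi-\chi_x)\zeta\big)\le C\Lambda\gamma^2\|\zeta\|_a^2 .
\end{equation}
Suppose that each $\cQ_a$ is within $K^{-1}\|\cdot\|_a^2$ of a convex combination of $\|\cdot\|_a^2$ and some $\cQ^e_a$. Then the matrix of $\sum_a\cQ_a$, restricted to any set of sites, has an inverse with entries bounded by $K^C\exp(-c|x-x'|/(K\Lambda))$.
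\end{lemma}
\begin{proof}
Near $x$, the field $(\chi-\chi_x)\zeta$ is the affine field $K^{-1}(\nabla\chi\cdot(x'-x))\zeta_x$ plus a remainder of size $\lesssim\gamma K^{-2}(|\zeta_x|+Kg^\ell_x(\zeta)^{1/2})$. Applying (A3) to the two parts gives \eqref{eqCommutator}. The same bound holds for the other terms of $\cQ_a^e$ and of $\|\cdot\|_a^2$.

With $\phi=\chi-\chi_x$, the associated bilinear form satisfies
\[
q_x(\ee^\chi\zeta,\ee^{-\chi}\zeta)=q_x(\zeta\cosh\phi)-q_x(\zeta\sinh\phi)\ge\tfrac12q_x(\zeta)-q_x(\zeta(\cosh\phi-1))-q_x(\zeta\sinh\phi).
\]
For $\gamma=c/\Lambda$ we obtain $\sum_a\cQ_a(\ee^\chi\zeta,\ee^{-\chi}\zeta)\ge c\Lambda^{-1}\sum_a\|\zeta\|_a^2$. The conjugated matrix therefore has an inverse of norm at most $K^C$. As in the Combes--Thomas method \cite{CT}, we finish by taking $\chi$ to be $\gamma$ times a smoothed distance.
\end{proof}

Fix $a$ and $e\in M$. Restrict $u'$ to the cube of radius $l_1$ about $a$, and regard this cube as a small torus. On it consider the quadratic problem obtained from $\sum h_{a'}$ by replacing $v_x(e+\psi)$ with $q_x(\psi)$ and $\varphi$ with the identity. Let $\psi^*$ be its minimiser, and let $q_a^*(u'-e)$ be the value of the $a$-th term there. Define
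\[
\cD_x\psi=\big(\psi_x^\parallel,\ K(\psi_{x'}-\psi_x^\parallel)_{|x'-x|\le\ell}\big).
\]

\begin{proposition}\label{propBackground}
If $|u'-e|\le K^{-1/100}r_1$ on the small torus, then $\sum h_{a'}$ has a unique critical point $\bar u^a$ with $|\bar u^a-e|\le r_1$. As functions of $u'$,
\begin{equation}\label{eqBackground}
|\cD_x\psi^*|\lesssim|u'-e|,\quad \cD_x(\bar u^a-e-\psi^*)=O_{r_1}(\eta r_1),\quad h_a(\bar u^a)=q_a^*(u'-e)+O_{r_1}(\eta r_1^2).
\end{equation}
Moreover, $\Lambda^{-1}\|\psi^*\|_a^2+q_a^*\le C\sum_{|a'-a|\le l_1}|u'_{a'}-e|^2$, and $q_a^*\le C\Lambda|\mathsf F|^2$ on the field $\mathsf F(a'-a)$.
\end{proposition}
\begin{proof}
Uniqueness follows from strict convexity on the ball. Let $f_x(\psi)=r_1^{-2}v_x(e+r_1\psi)$. By \eqref{eqFlat} and interpolation, $f_x$ and $Df_x$ are $O_1(T^{-1/4})$ as functions on the tangent constants. Apply Taylor's formula about $\psi_x^\parallel$, with a second-order remainder. As a function of $\cD_x\psi$ in the ball of radius $\frac12$, we obtain
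\begin{equation}\label{eqStructure}
K^2f_x(\psi)=K^2q_x(\psi)+N_x(\cD_x\psi),\qquad N_x=O_1(\eta).
\end{equation}
Give each old site the mass $K^{-3}$. Let $\mathcal L$ be the Hessian of $K^2\sum_x q_x$ for the counting measure, and let $\mathcal G=(\mathcal L+\cA^*\cA)^{-1}$. The equation for a critical point is
\begin{equation}\label{eqFixed}
\psi=\mathcal G\cA^*(u'-e)/r_1-\mathcal G\cD^*DN(\cD\psi).
\end{equation}
We claim that $\cD\mathcal G\cD^*$ has norm $\lesssim1$ on $\ell^\infty$. Since $\psi_x$ is a bounded function of $\cD_x\psi$, the same bound then holds with $\cD$ or $\cD^*$ omitted. The contraction principle and implicit differentiation of \eqref{eqFixed} give \eqref{eqBackground}.

To prove the claim, let $\mathcal G_0=(\mathcal L+1)^{-1}$. By Lemma \ref{lemmaForm}, the symbols $\mathcal L(k)+1$ and $\cD(k)^*\cD(k)$ are comparable up to logarithmic factors. Also $|\cD(k)t|\gtrsim(1+K|k|)|t|$, and the derivatives of $\cD(k)$ are $\lesssim K$. Hence the derivatives of order $j$ of the symbol of $\cD\mathcal G_0\cD^*$ are $\lesssim(|k|+1/K)^{-j}$. Divide this symbol into $O(\ln K)$ dyadic pieces. Integration by parts shows that each piece has a kernel of $\ell^1$ norm $\lesssim1$. This proves the claim for $\mathcal G_0$.

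By Plancherel's formula, $\mathcal G_0$ maps $L^2$ to $\ell^\infty$ with norm $\lesssim1$. By Lemma \ref{lemmaPoincare}, $\mathcal G$ has norm $\lesssim1$ on $L^2$. The small torus has mass $\lesssim1$. With $\mathcal M=1-\cA^*\cA$, the claim now follows from
\[
\mathcal G=\mathcal G_0+\mathcal G_0\mathcal M\mathcal G_0+\mathcal G_0\mathcal M\mathcal G\mathcal M\mathcal G_0 .
\]

The bound on $\psi^*$ and $q^*_a$ follows by comparison with the trial field $0$. The operators $\cA$ and $\cA^*$ preserve affine functions, and by inversion symmetry $\mathcal L$ acts on them as $\mathcal L(0)$. Thus $(1+\mathcal L(0))^{-1}\mathsf F(x/K-a)$ solves the linear problem with data $\mathsf F(a'-a)$, away from the faces of the cube. By Lemma \ref{lemmaDecay}, it agrees with $\psi^*$ near $a$ up to a negligible error. Near each $x\in U_a$, write it as a constant plus an affine field vanishing at $x$. The constant contributes at most $C|\mathsf F|^2$ to $K^2q_x$, and the affine part at most $C\Lambda|\mathsf F|^2$.
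\end{proof}

We now define a background for every $u'$. Let
\[
\Theta_a(l,t)=\prod_{|a'-a|\le l}\Theta\Big(\frac{\cE^1_{a'}(u')}{t\tau^2}\Big).
\]
Choose a smooth $\omega_2\ge0$, supported within distance $l_2$ of the origin, whose integer translates sum to $1$ and whose first and second derivatives are at most $Cl_2^{-4}$. For $x$ in the cell $a$, put
\begin{equation}
\bar u_x=u'_a+\Theta_a(l_1,4)(\bar u^a_x-u'_a),\qquad \chi_x=\sum_{a'}\omega_2(x/K-a')\Theta_{a'}(5l_2,2),\qquad \theta_a=\Theta_a(20l_2,1).
\end{equation}
Call $a$ \emph{good} if $\cE^1(u')\le4\tau^2$ within distance $3l_2$ of $a$. If $\theta_a>0$, then $\chi=1$ on the sites on which $h_a$ depends. If $\chi$ is non-zero at any of those sites, then $a$ is good.

Let $a$ be good, and take $e=\Pi u'_a$. The difference of two nearby fields $\bar u^{a'}$ solves a homogeneous linear equation within distance $l_1/2$ of $a$. It is negligible near $a$ by Lemma \ref{lemmaDecay}. Thus, near $a$ and up to negligible errors, $\bar u$ equals $\bar u^a$ and is a critical point of $H=\sum h_{a'}$. By \eqref{eqBackground} and \eqref{eqStructure}, for $x\in U_a$,
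\begin{equation}\label{eqGood}
|\cD_x(\bar u-e)|\lesssim\tau,\qquad |v_x(\bar u)|\lesssim K^{-2}\tau^2,\qquad |Dv_x(\bar u)\zeta|\lesssim K^{-2}\tau|\cD_x\zeta| .
\end{equation}
Define
\begin{equation}
\begin{split}
\tilde v_a&=\theta_ah_a(\bar u)+(1-\theta_a)\Big(\kappa\,\cE^1_a(u')-\frac\kappa4\cE^{l_1}_a(u')-\frac{\tau^2}K\Big),\\
\delta_a(\zeta)&=h_a(\bar u+\zeta)-Dh_a(\bar u)[\chi\zeta]-\tilde v_a .
\end{split}
\end{equation}
The next inequality holds for all fields, however large.

\begin{proposition}\label{propCalibration}
We have $\delta_a(\zeta)\ge K^{-C}\big(\|\zeta\|_a^2+1_{\theta_a=0}(\tau^2+\cE^1_a(u'))\big)$.
\end{proposition}
\begin{proof}
Let $u=\bar u+\zeta$. Suppose first that $\chi$ vanishes on the sites of $h_a$. Then $\theta_a=0$, and the claim follows from \eqref{eqCoercive} and $\|\bar u-u'_a\|_a^2\le K^C(\tau^2+\cE^{l_1}_a)$. We may therefore assume that $a$ is good.

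We first show that, for $x\in U_a$,
\begin{equation}\label{eqBregman}
v_x(u)-v_x(\bar u)-Dv_x(\bar u)\zeta\ge c\Lambda^{-1}g^\ell_x(\zeta)-K^{-7/3}|\zeta_x|^2 .
\end{equation}
Let $|\zeta|$ be the maximum over the range of $v_x$, so that $|\zeta|^2\lesssim|\zeta_x|^2+g^\ell_x(\zeta)$. If $|\zeta|\le r/4$, then \eqref{eqBregman} follows from Taylor's formula and Lemma \ref{lemmaForm}. Otherwise we use (A1), \eqref{eqGood} and
\[
|\zeta_x^\perp|\lesssim d(u_x)^{1/2}+|\zeta|^2+\tau/K .
\]
By Young's inequality, the left-hand side of \eqref{eqBregman} is at least $c\Lambda^{-1}g_x^\ell(\zeta)$ minus a quantity
\[
\lesssim K^{-2}(\tau^2+\tau|\zeta|)+\tau|\zeta|^2+\sigma\lesssim K^{-2}(\tau/r)|\zeta|^2 .
\]
This proves \eqref{eqBregman}. The corresponding remainder for $\pi_{a'}$ is $\frac12|\cA(\varphi(u)-\varphi(\bar u))_{a'}|^2$, up to an error $\lesssim\tau\|\zeta\|_a^2$. After decreasing the constant in $\kappa$, Lemma \ref{lemmaPoincare} gives
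\begin{equation}\label{eqBregmanH}
h_a(u)-h_a(\bar u)-Dh_a(\bar u)\zeta\ge(4\kappa-K^{-1/4})\|\zeta\|_a^2 .
\end{equation}
Together with \eqref{eqCoercive} for $\bar u$, this settles the case $\theta_a>0$.

Let $\theta_a=0$. Write $h_a=\sum_\iota h_\iota$ for its terms in $v_x$ and $\pi_{a'}$, and let $\chi_\iota$ be the value of $\chi$ at $x$ or at $Ka'$. Let $b_\iota=h_\iota(u)-h_\iota(\bar u)-Dh_\iota(\bar u)\zeta$. Then
\[
\Sigma:=h_a(u)-\sum_\iota\chi_\iota Dh_\iota(\bar u)\zeta=\sum_\iota\chi_\iota\big(h_\iota(\bar u)+b_\iota\big)+(1-\chi_\iota)h_\iota(u).
\]
Both \eqref{eqCoercive} and \eqref{eqBregmanH} were obtained by adding termwise lower bounds that are non-negative apart from the stated errors. Either all $\chi_\iota\ge\frac13$ or all $\chi_\iota\le\frac23$. Hence
\[
\Sigma\ge\tfrac43\kappa\big(\cE_a^1+\min(\|\zeta\|_a^2,\|u-u'_a\|_a^2)\big)-K^{-1/4}\|\zeta\|_a^2-K^3\sigma .
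\]
We have $\sum_{|a'-a|\le l_1}|u'_{a'}-e|^2\le Cl_1^7\cE_a^{l_1}$. Proposition \ref{propBackground} therefore bounds both $q_a^*$ and $\|\bar u-u'_a\|_a^2$ by $l_1^8\cE_a^{l_1}+K^{-2}\tau^2$. So the minimum above is at least
\[
l_1^{-9}\big(\tfrac12\|\zeta\|_a^2-l_1^8\cE^{l_1}_a-K^{-2}\tau^2\big).
\]
It remains to bound $\sum_\iota Dh_\iota(\bar u)[(\chi-\chi_\iota)\zeta]$. By \eqref{eqBackground}, we may replace it by its value in the quadratic problem, with an error of at most $K^{-2}\tau\|\zeta\|_a$. The Cauchy--Schwarz inequality and \eqref{eqCommutator} bound this value by $C\Lambda l_2^{-1}(q_a^*+\|\zeta\|_a^2)$. Since $l_2=l_1^{20}$ and $l_1\ge\Lambda^3$, all of the errors are absorbed by $\frac23\kappa l_1^{-9}\|\zeta\|_a^2$, $\frac\kappa4\cE_a^{l_1}$ and $\tau^2/K$.
\end{proof}

\subsection{Integrating the fluctuations}
\begin{proposition}\label{propFluctuation}
The density of $u'$ is proportional to $\exp(-\beta'\sum_a(\tilde v_a+v^f_a))\,\Xi'$, where
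\[
v_a^f=O_{r'}(K^C/\beta)-\beta'^{-1}\sum_i\ln\varphi'(u'_{a,i})
\]
has range at most $\ell'$. The polymer sum $\Xi'$ satisfies (A4) at the new scale, for any orbit within distance $r'$ of $M$. The families $v^f_a$ and $\cW'$ have the symmetries required in Definition \ref{defAdmissible}.
\end{proposition}
\begin{proof}
Blocks now mean blocks of the new scale, which we also regard as sets of old sites.

\emph{A Gaussian field of finite range.} Let
\[
\cQ_a(\zeta)=\tfrac12\theta_aD^2h_a(\bar u)[\zeta,\zeta]+(1-\theta_a)\|\zeta\|_a^2,\qquad \sum_a\cQ_a(\zeta)=\tfrac12\langle\zeta,\cH\zeta\rangle .
\]
The spectrum of $\cH$ lies in $[K^{-C},K^C]$, and Lemma \ref{lemmaDecay} applies to it. Let $\hat B$ be the union of $B$ and the adjacent blocks of lower colour. Let $\mathcal G_B$ be the inverse of the restriction of $\cH$ to $\hat B$, and define
\[
\mathcal C_B=\mathcal G_B1_B(1_B\mathcal G_B1_B)^{-1/2},\qquad \mathcal C=\sum_B\mathcal C_B,\qquad \mathsf l_B=\tfrac12\ln\det(1_B\mathcal G_B1_B).
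\]
The matrix $\mathcal C$ is block triangular, so $\ln\det\mathcal C=\sum_B\mathsf l_B$. Also $\mathcal C_B^*\cH\mathcal C_B=1_B$.

Let $B'\ne B$ have colour at most that of $B$. Every field in the range of $\cH\mathcal C_B$ vanishes on $\hat B\setminus B$, and no block of $\hat B'\setminus\hat B$ is adjacent to $B$. By Lemma \ref{lemmaDecay}, $\mathcal C_{B'}^*\cH\mathcal C_B$ is negligible. Thus $\mathcal C^*\cH\mathcal C-1$ is negligible and has finite range.

Substitute $u=\bar u+\zeta$ in \eqref{eqNewDensity}, with $\zeta=\beta'^{-1/2}\mathcal Cw$. Let $\vartheta_B$ be the product of $\Theta(2\cE^1_a/\tau^2)$ over the sites within six blocks of $B$. We define $v_a^f$ by sharing $-\vartheta_B\mathsf l_B/\beta'$ equally among the sites of $B$, and including the Jacobian of $\varphi$. With $w$ a standard Gaussian field, we then have
\[
\Xi'=\EE\Big[\tilde\Xi(u)\prod_B\ee^{-\Delta_B}\Big],
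\]
where
\[
\Delta_B=\beta'\sum_{a\in B}(\delta_a-\cQ_a)+\sum_{x\in B}\big(\beta'\chi_x\partial_xH(\bar u)\cdot\zeta_x+R_x(u)\big)+\tfrac12\langle1_Bw,(\mathcal C^*\cH\mathcal C-1)w\rangle-(1-\vartheta_B)\mathsf l_B .
\]
This depends only on $u'$ and $w$ in $B^+$.

\emph{Bounds for one block.} We take the new norm $\|\cdot\|'$ in $u'$ at fixed $w$, and write $|w|_X$ for the Euclidean norm on $X$. On the support of $\vartheta_B$, the relevant entries of $\cH$ satisfy $r'^j|D^j\cH|\le K^C\eta$ for $j\ge1$. The matrices $\mathcal C_B$ and the numbers $\mathsf l_B$ are analytic in $\cH$ on a ball of radius $K^{-C}$. They are therefore $O_{r'}(K^C)$ there, which proves the claim about $v_a^f$. Everywhere, their derivatives and those of $\bar u$ are bounded by powers of $\beta$.

Suppose that $\cE_a^1\le\tau^2/2$ within six blocks of $B$, and that $|w|_{B^+}\le T^{1/20}$. Then $\delta_a-\cQ_a$ is a cubic Taylor remainder, and $\tilde G(B)=1$. Using \eqref{eqRemainder},
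\[
\|\Delta_B\|'\le K^C\eta r_1^{-1}\beta^{-1/2}T^{3/20}+T^{-1}\le T^{-1/3}.
\]
In general, $\|\Delta_B\|'\le(\beta(1+|w|_{B^+}+|u'|))^C$ and $\|\ee^{-\Delta_B}\|'\le \ee^{-\Delta_B}(1+\|\Delta_B\|')^J$. By \eqref{eqBad} and \eqref{eqGood},
\[
\ln\tilde G(B)\le K^CT^{-1/2}\beta\sum_{a\in B}\big(\|\zeta\|_a^2+1_{\theta_a=0}(\tau^2+\cE_a^1)\big).
\]
Proposition \ref{propCalibration} therefore gives, with $\nu=K^{-C}$,
\[
\ln\tilde G(B)-\Delta_B\le(1-\nu)\beta'\sum_{a\in B}\cQ_a+\beta^{-1}|w|_{B^+}^2+K^C .
\]
If the first of the two suppositions fails, then $G'(B^+)\ge\exp(T^{1/2}(1+|u'|^2))$. This is so for every orbit within $r'$ of $M$, because $\tau=\Lambda r'$. If the second fails, then $T^{-1/20}|w|_{B^+}^2\ge T^{1/20}$. In all cases, therefore,
\begin{equation}\label{eqBlock}
\begin{gathered}
\|\ee^{-\Delta_B}-1\|'\le T^{-1/4}+\mathcal P_B,\qquad \|\ee^{-\Delta_B}\|'\,\tilde G(B)\le2+\mathcal P_B,\\
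\mathcal P_B=\ee^{-T^{1/50}}G'(B^+)^{1/21^3}\exp\Big((1-\nu)\beta'\sum_{a\in B}\cQ_a+T^{-1/20}|w|^2_{B^+}\Big).
\end{gathered}
\end{equation}
Let $\mathcal B$ be a set of blocks. The sum over $\mathcal B$ of the last exponents is a quadratic form in at most $K^C|\mathcal B|$ coordinates of $w$. Since every $\cQ_a\ge0$, this form is at most $\frac12(1-\frac\nu2)|w|^2$. Hence, if $X$ contains $B^+$ for each $B\in\mathcal B$,
\begin{equation}\label{eqGaussian}
\EE\Big[\ee^{|w|_X^2/\beta}\prod_{B\in\mathcal B}\mathcal P_B\Big]\le \ee^{|X|}G'(X)\exp\big(-(T^{1/50}-K^C)|\mathcal B|\big).
\end{equation}

\emph{Regrouping.} Insert \eqref{eqXiTilde} into $\Xi'$. Keep the factor $\ee^{-\Delta_B}$ on blocks that meet a bad polymer, and expand it as $1+(\ee^{-\Delta_B}-1)$ on the others. The objects are the expanded blocks, the bad polymers and the long polymers. The support of an object is the union of $B^+$ over the blocks that it meets. For an old polymer $X$, this has at most $C(1+|X|/b)$ blocks. Terms with disjoint supports are independent, so the weights are multiplicative.

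Consider a term with total support $X'$. Composing its old factors with $\bar u+\zeta$ multiplies the norm of their product by at most $\beta^C\ee^{|w|_{X'}^2/\beta}$. The exponential in \eqref{eqXiTilde} has norm at most $\prod_{X\in\mathcal X}\ee^{|X|}$. By \eqref{eqBlock} and \eqref{eqGaussian}, the bound in Lemma \ref{lemmaGrouping} holds with the sizes
\[
2T^{-1/4},\qquad \beta^C\ee^{-T^{1/2}}(\ee\eta^{1/2})^{|X|},\qquad \beta^C\eta^{|X|/3}\quad(|X|>b/2)
\]
for the three kinds of object. The summability condition holds for the first kind because $A$ is large, and the other two kinds make a negligible contribution to it.

Finally, $2b$ divides $K$, so every step of the construction commutes with the required symmetries.
\end{proof}

\subsection{Recovering the rotational symmetry}
In this subsection we write $u$ for $u'$. Without changing the sum over $a$, replace $\tilde v_a$ by
\[
v_a^\circ=\tilde v_a+\tfrac14\kappa(g_a^{l_1}-g_a^1)+\tfrac34\kappa(g_a^{\ell'}-g^1_a).
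\]
This family is covariant under all translations of the new lattice and under inversion. If $\theta_a<1$, then $\cE_a^{\ell'}\gtrsim\tau^2$. By \eqref{eqCoercive}, and by comparison of $\bar u^a$ with the constant field $e$,
\begin{equation}\label{eqCirc}
v_a^\circ\ge\tfrac12\kappa\,\cE_a^{\ell'}-K^3\sigma,\qquad v_a^\circ(e)\le K^3\sigma\quad(e\in M).
\end{equation}
By Proposition \ref{propBackground}, we have $|D^jv^\circ_a|\lesssim r'^{2-j}$ everywhere for $j\ge2$. For $|u-e|\le10r'$,
\begin{equation}\label{eqContract}
|D^jv^\circ_a(u)|\lesssim\eta r_1^{2-j}\le K^{-1/4}\eta' r'^{2-j}\qquad(j\ge3).
\end{equation}
The non-quadratic terms have thus contracted. However, the error in \eqref{eqCirc} has grown. It measures a possible preference for particular directors, and we must show that there is no such preference.

Let $W(Y)$ be the value of $v_a^\circ$ on the constant field $Y$. By Lemma \ref{lemmaForm} applied to $v^\circ$, the function $W$ is uniformly convex on the normal disc of radius $r'$ at $e\in M$. Its minimiser $\hat e$ on this disc satisfies $|\hat e-e|\le K^2\sigma^{1/2}$. By implicit differentiation, $\hat e-e=O_{r'}(r')$ as a function of $e$. Let $\hat e_*$ minimise $W$ among the points $\hat e$. Call $u$ \emph{flat} at $a$ if $|u-\Pi u_a|\le r'$ within distance $\ell'$ of $a$.

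\begin{lemma}\label{lemmaValley}
There are functions $\Upsilon_a=O_{r'}(T^{-1/5}r'^2)$, with the range and symmetries of $v_a^\circ$, such that $\sum_a\Upsilon_a=0$ and $\hat v_a=v_a^\circ-\Upsilon_a-W(\hat e_*)$ has the following property. If $u$ is flat at $a$ and $e=\Pi u_a$, then
\begin{equation}\label{eqValley}
\hat v_a\ge W(\hat e)-W(\hat e_*)+c\Lambda^{-1}\big(|u_a-\hat e|^2+g^{\ell'}_a(u)\big).
\end{equation}
Otherwise $\hat v_a\ge c\Lambda^{-1}\cE_a^{\ell'}\gtrsim r'^2$. In particular, $\hat v_a\ge0$.
\end{lemma}
\begin{proof}
For $0<|y|\le\ell'$, let $\mathsf b_y(Y)=\Theta(d(Y)/r'^2)\,\partial_{a+y}v_a^\circ(\widehat{\Pi Y})$. By inversion symmetry, $\mathsf b_{-y}=\mathsf b_y$. We have $|\mathsf b_y|\le T^{-1/3}r'$, and so $\mathsf b_y=O_{r'}(T^{-1/4}r')$ by interpolation. Put
\[
\Upsilon_a=\frac12\sum_y\Theta\Big(\frac{|u_{a+y}-u_a|^2}{r'^2}\Big)\big(\mathsf b_y(u_a)+\mathsf b_y(u_{a+y})\big)\cdot(u_{a+y}-u_a).
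\]
These functions sum to zero by antisymmetry, and they vanish on constants. By construction, $D\hat v_a(\hat e)\psi=DW(\hat e)\psi_a$, which vanishes when $\psi_a$ is normal to $M$ at $e$. Taylor's formula with $\psi=u-\hat e$ and Lemma \ref{lemmaForm} give \eqref{eqValley}. The other case follows from \eqref{eqCirc}.
\end{proof}

By (A4), $|\Xi'|\le \ee^{|\TT|}G'(\TT)$, and Lemma \ref{lemmaValley} gives $\ln G'(\TT)\le\frac14\beta'\sum\hat v_a$. If $|u-\hat e_*|\le\beta'^{-1/2}$ everywhere, then $\beta'\hat v_a\lesssim1$, and the cluster expansion gives $\Xi'\ge \ee^{-|\TT|}$. These two estimates determine the normalising constant up to a factor $\exp(K^C|\TT|)$. We conclude that
\begin{equation}\label{eqStability}
\mathbb P\big(|u-\hat e_*|\le\beta'^{-1/2}\text{ everywhere}\big)\ge \ee^{-K^C|\TT|},\qquad \EE\exp\Big(\frac{\beta'}2\sum_a\hat v_a\Big)\le \ee^{K^C|\TT|}.
\end{equation}
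Neither bound involves $\sigma$.

\begin{proposition}\label{propRotation}
For every $R\in\mathrm{SO}(3)$, we have $W(R\hat e_*)-W(\hat e_*)\le K^C/\beta$.
\end{proposition}
\begin{proof}
Measure lengths in units of $L=L_{k+1}$. Let $\omega_K$ be a fixed smooth radial probability density, dilated so that its support has radius $K$. Define
\[
\mathcal X(y)=\frac1{NL^3}\sum_{(y',p)}\omega_K(y-y')\Phi(p).
\]
Take a rotation-invariant norm $|\cdot|_*$ on $E$. For $Y\in E$ consider the pressure
\[
\mathfrak p(Y)=\lim_{|\TT|\to\infty}\frac1{|\TT|}\ln\EE\exp\Big(-\beta'^{1/2}\int\min(|\mathcal X(y)-Y|_*,1)\,dy\Big).
\]
The added interaction is bounded and has finite range. Emptying a layer along a surface therefore changes the logarithm of a partition function by at most a multiple of the area. So the limit exists, and it can be computed along cubes of any orientation. The convergence is locally uniform, since the functions are uniformly Lipschitz in $Y$. The definition involves no lattice, and hence
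\[
\mathfrak p(RY)=\mathfrak p(Y).
\]

The translates of $\omega$ reproduce polynomials of degree less than $m$. By the usual quasi-interpolation \cite{dB}, there are coefficients $|c_{y,a}|\le CK^{-3}$, vanishing for $|a-y|>2K$, such that
\[
\Big|\omega_K(y-\cdot)-\sum_ac_{y,a}\,\omega(\cdot-a)\Big|\le CK^{-3-m}.
\]
Here $K^{-m}\le C\beta^{-2}$, and in particular $\sum_ac_{y,a}=1+O(\beta^{-2})$. Let $\mathcal Y(y)=\sum_ac_{y,a}\varphi(u_a)$. Lemma \ref{lemmaNoise} gives
\begin{equation}\label{eqCompare}
\EE\exp\Big(c\beta'^{1/2}\int|\mathcal X-\mathcal Y|\,dy\Big)\le \ee^{C|\TT|}.
\end{equation}
By \eqref{eqCompare}, on at least half of the event in \eqref{eqStability} the spatial mean of $|\mathcal X-\mathcal Y|$ is at most $K^C\beta^{-1/2}$. Thus $\mathfrak p(\hat e_*)\ge-K^C$, and so $\mathfrak p(R\hat e_*)\ge-K^C$.

It follows that, with probability at least $\exp(-K^C|\TT|)$, the spatial mean of $\min(|\mathcal X-R\hat e_*|,1)$ is at most $K^C\beta^{-1/2}$. By \eqref{eqCompare} and the second part of \eqref{eqStability}, this event contains a configuration for which
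\[
\avg_y\min(|\mathcal Y(y)-R\hat e_*|,1)\le K^C\beta^{-1/2},\qquad \avg_a\hat v_a\le K^C/\beta .
\]
By Markov's inequality there is a point $y$ with $|\mathcal Y(y)-R\hat e_*|\le K^C\beta^{-1/2}$ and with $\hat v_a\le K^C/\beta$ for all $|a-y|\le2K$. The field is flat at these sites. By \eqref{eqValley}, there is a point $\hat e$ with
\[
W(\hat e)-W(\hat e_*)\le K^C/\beta,\qquad |\hat e-R\hat e_*|^2\le K^C/\beta .
\]
The function $W-W(\hat e_*)$ is non-negative and has second derivative $\lesssim1$. Its value at $R\hat e_*$ is therefore at most twice its value at $\hat e$, plus $K|\hat e-R\hat e_*|^2$.
\end{proof}

\begin{theorem}\label{theoremStep}
If the density of $u^k$ is $(\beta,M)$-admissible, then the density of $u^{k+1}$ is $(\beta',M')$-admissible, for an orbit $M'$ within distance $\beta^{-1/3}$ of $M$.
\end{theorem}
\begin{proof}
Let $e=\Pi\hat e_*$. Let $e'$ be the mean of $R\hat e_*$ over the stabiliser of $e$, and let $M'$ be its orbit. The points being averaged lie within $CK^2\sigma^{1/2}\ll\beta^{-1/3}$ of $e$. By Lemma \ref{lemmaForm}, $D^2W\ge-K\eta$ within distance $r'$ of $M$. Jensen's inequality and Proposition \ref{propRotation} then give, on all of $M'$,
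\[
W-W(\hat e_*)\le K^C/\beta+K^C\eta\sigma\le K^C/\beta .
\]
Each normal disc of $M$ meets $M'$. Applying \eqref{eqValley} to the constant field at the point of intersection gives $\dist(\hat e,M')^2\le K^C/\beta$ for every $e\in M$.

Set $v_a'=\hat v_a+v_a^f$. By Lemma \ref{lemmaValley}, it satisfies (A1) for $M'$, with coercivity constant $c/\Lambda$ and error $K^C/\beta\le\sigma'$. Condition (A2) and the first part of (A3) follow from \eqref{eqContract} and the bounds on $D^jv_a^\circ$, $\Upsilon_a$ and $v_a^f$. For the second part of (A3), take $q'_a=\frac12D^2\hat v_a$ at the given point of $M'$. The terms added to $\tilde v_a$ to form $v_a^\circ$ vanish on affine fields. Proposition \ref{propBackground} therefore gives $q'_a\le C\Lambda|\mathsf F|^2$ on such fields, and also $|q'_a|\le Cl_1^3\le\ell'$.

The constants $c,C$ here do not depend on $\varkappa$, while $\Lambda'/\Lambda\ge(1+\frac12A^{-6})^\varkappa$. So (A1) and (A3) hold with $\Lambda'$ once $\varkappa$ is large. Condition (A4) is Proposition \ref{propFluctuation}.
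\end{proof}

\section{Long-range order}\label{secOrder}
\begin{theorem}[Nematic order for hard rods]\label{theoremMain}
Let $\mathcal I$ be a compact set of regular values, for instance any compact interval of sufficiently large numbers. There is $\varepsilon_0>0$ such that, for $z\in\mathcal I$ and $\varepsilon<\varepsilon_0$, there are numbers $\rho_\varepsilon>0$ and $S_\varepsilon\ne0$ with the following properties.
\begin{enumerate}
\item Every translation-ergodic Gibbs measure $\mu$ has $\rho_\mu=\rho_\varepsilon$ and $Q_\mu=S_\varepsilon(n\otimes n-\frac13I)$ for some $n\in\mathbb S^2$.
\item Every $n$ occurs. In particular, there are uncountably many translation-ergodic Gibbs measures, and none of them is rotation invariant.
\item $|\rho_\varepsilon-\rho_0|+|S_\varepsilon-S_0|\le C\varepsilon^{1/3}$, and $f_\mu-f_n$ tends weakly to zero as $\varepsilon\to0$, uniformly in $\mu$.
\end{enumerate}
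\end{theorem}
\begin{proof}
By Proposition \ref{propFirst} and Theorem \ref{theoremStep}, the density of $u^k$ is $(\beta_k,M_k)$-admissible for every $k$, on all sufficiently large tori. The induction continues because $\sum_k\beta_k^{-1/3}\le C\varepsilon^{1/3}$, so the orbits stay close to $M_0$. The functions $v_x$ are constructed locally, so the orbits do not depend on the torus. They converge to an orbit $M_\infty$. Its points $e_\infty(n)$ are fixed by the stabiliser of $\pm n$, and $|e_\infty(n)-e_0(n)|\le C\varepsilon^{1/3}$.

Let $\mu$ be a translation-ergodic Gibbs measure, and fix $k\ge1$. Take the rods centred in $[2,L-2]^3$ and place them on the torus of side $L$. Emptying a layer of width $2$ changes a partition function by a factor of at most $\exp(CNL^2)$. By the Gibbs property, the law of these rods therefore has density at most $\exp(CNL^2)$ with respect to the Gibbs measure on the torus.

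Form the fields from this configuration, and apply Jensen's inequality to \eqref{eqStability} and Lemma \ref{lemmaNoise}. In the limit $L\to\infty$, the spatial means of $\EE\,d(u^k_x)$ and $\EE|Y^k_x-X_x^k|$ are at most $K^C/\beta_k$ and $C\beta_k^{-1/2}$ respectively. Since $\dist(\varphi(u),M_k)\le C(d(u)^{1/2}+d(u))$, translation invariance gives
\[
\EE_\mu\dist(X^k_x,M_k)\le\beta_k^{-1/3}.
\]
By the mean ergodic theorem, $X_x^k\to\int\Phi f_\mu\,dp$ in $L^1(\mu)$ as $k\to\infty$. Hence $\int\Phi f_\mu\,dp=e_\infty(n)$ for some $n$.

Applying $\mathsf Q$ gives (1) and the estimate in (3). In particular $S_\varepsilon\ne0$, by Lemma \ref{lemmaProfile}. Rotating $\mu$ gives (2). The functions $f_\mu$ are even and bounded by $z$, and the degree $j_0$ may be taken arbitrarily large. This gives the weak convergence.
\end{proof}

\begin{corollary}
Under the same assumptions, let $\mu$ be any translation-invariant Gibbs measure. The mean of $\frac32(p\cdot p')^2-\frac12$ over all pairs of rods centred in a ball of radius $L$ converges almost surely to $S_\varepsilon^2>0$ as $L\to\infty$.
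\end{corollary}
\begin{proof}
This mean is $\frac32$ times the squared norm of the empirical Q-tensor. Apply the ergodic theorem and Theorem \ref{theoremMain} to each ergodic component of $\mu$.
\end{proof}

\subsection{Summary}
For small $z$ the Gibbs measure is unique \cite{Ru}, and hence isotropic. Theorem \ref{theoremMain} therefore shows that a gas of sufficiently long hard spherocylinders, of fixed shape, undergoes a phase transition at which rotational symmetry is broken. For large $z$ the ordered states have prolate uniaxial Q-tensors, and they are described asymptotically by the minimisers of \eqref{eqOnsager}.

Three matters are not settled here. We have not shown that the ordered states have no positional order, since a translation-ergodic measure could in principle be a mixture of periodic ones. We have verified regularity only for large $z$, so we do not locate the transition. Finally, the volume fraction is of order $\varepsilon$, so the regime near saturation considered in \cite{Na,Ta} is not covered.

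\appendix
\section{The minimisers of $\cF$ at large activity}\label{appRegular}
We prove Proposition \ref{propRegular}. The scaling limit that we use is the one described by van Roij and Mulder \cite{RM}. On $\mathbb R^2$, let
\[
\cK_\infty G(x)=\frac1{2\pi}\int|x-x'|G(x')\,dx',\qquad \cF_\infty(G)=\frac1{2\pi}\int G\ln G-G+\frac12G\,\cK_\infty G\,dx .
\]

\begin{lemma}\label{lemmaScaling}
Let $f$ minimise $\cF$, and let $\cK f$ be least at $n$. In normal coordinates $x$ about $n$, dilated by $z^{1/3}$, we have $f/z\le C\ee^{-c|x|}$ on the hemisphere. As $z\to\infty$, $f/z$ converges locally uniformly to a function $G=\ee^{-U}$ that does not depend on the choices made. Here $U=\cK_\infty G$ and $\nabla U(0)=0$.
\end{lemma}
\begin{proof}
Write $f=\rho g$ with $\int g=1$. For each $p'$,
\[
\int g\ln g+\frac\rho4\cK g(p')\ge-\ln\int \ee^{-\rho|p\times p'|/4}\,dp\ge2\ln\rho-C .
\]
Averaging against $g(p')$ gives $\cF(f)\ge\rho\big(\ln(\rho^3/z)-C+\frac\rho4\int g\cK g\big)$. Taking $g$ uniform on a cap of radius $1/\rho$, with $\rho$ a small multiple of $z^{1/3}$, shows that $\min\cF\le-cz^{1/3}$. For a minimiser, therefore, $\rho$ is comparable to $z^{1/3}$ and $\cK f(n)\le C$.

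Since $|p\times p'|$ satisfies the triangle inequality, $\big|\cK f(p)-\rho|p\times n|\big|\le C$. This gives the exponential bound. The rescaled functions $\cK f$ are uniformly Lipschitz, so subsequences converge, and their gradients converge by dominated convergence. Every limit $G$ solves the stated equations. Transplanting compactly supported trial functions to the sphere shows that $G$ minimises $\cF_\infty$.

The scaling $G\mapsto t^3G(t\,\cdot)$ shows that the least value of $\cF_\infty$ at mass $\rho$ has the form $\rho(3\ln\rho+C)$. So all minimisers have the same mass. Join two of them by displacement interpolation, with optimal map $\mathsf T$. Both the entropy and the interaction are convex along this path \cite{Mc}, so both must be affine. For the interaction, this forces $\mathsf T(x)-\mathsf T(x')$ to be parallel to $x-x'$ for almost every pair. Thus $\mathsf T$ is a dilation followed by a translation, and the entropy excludes a non-trivial dilation. Finally $D^2U>0$, so the condition $\nabla U(0)=0$ fixes the translation.
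\end{proof}

\begin{lemma}\label{lemmaPlanar}
If $h$ has at most linear growth, $h+\cK_\infty(Gh)=0$ and $\nabla h(0)=0$, then $h=0$.
\end{lemma}
\begin{proof}
Differentiating the scaling above shows that $h_0=3-x\cdot\nabla U$ satisfies $h_0+\cK_\infty(Gh_0)=3$. Pairing this with $Gh$ gives $\int Gh=0$.

Let $\mathcal L=\Delta-\nabla U\cdot\nabla$. The image of $C_c^\infty$ under $\mathcal L$ is dense in the functions of mean zero in $L^2(G)$ \cite{CFM}, so we can choose $\psi_j$ with $\mathcal L\psi_j\to h$. For $\psi\in C_c^\infty$, integration by parts gives
\[
\int G(\mathcal L\psi)^2+G\mathcal L\psi\,\cK_\infty(G\mathcal L\psi)=\int G|D^2\psi|^2+\frac1{4\pi}\iint w\cdot D^2|x-x'|\,w\;G(x)G(x')\,dx\,dx',
\]
where $w=\nabla\psi(x)-\nabla\psi(x')$. The last term is non-negative, and the left-hand side tends to zero along $\psi_j$. Hence $D^2\psi_j\to0$ in $L^2(G)$.

A log-concave density satisfies a Poincar\'e inequality \cite{Bo}, so $\nabla\psi_j$ approaches the constants. As $\nabla U$ is bounded, $h=t\cdot\nabla U$ for some $t\in\mathbb R^2$. Then $0=\nabla h(0)=D^2U(0)t$, and so $t=0$.
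\end{proof}

\begin{proof}[Proof of Proposition \ref{propRegular}]
Let $f,\tilde f$ be minimisers with the same point $n$, and let $\bar f$ lie between them. We claim that for large $z$, the only solution of
\[
h+\cK(\bar fh)=0,\qquad \nabla h(n)=0
\]
is $h=0$. Otherwise, take solutions along a sequence $z\to\infty$, normalised so that $\sup|h|/(1+|x|)=1$ in the rescaled coordinates. By the equation and Lemma \ref{lemmaScaling} they are uniformly Lipschitz. A subsequence converges to a function as in Lemma \ref{lemmaPlanar}, and hence to zero. The rescaled kernel is at most $|x|+|x'|$, so the equation and dominated convergence give $\sup|h|/(1+|x|)\to0$. This is a contradiction.

Apply the claim to $h=\cK(f-\tilde f)$, with $\bar f$ the logarithmic mean of $f$ and $\tilde f$. This gives $f=\tilde f$. The minimiser with a given $n$ is thus unique, and so it is axially symmetric about $n$. Now take $\bar f=f$. The claim shows that $k\mapsto\nabla(k/f)(n)$ is injective on the kernel of the second variation. This kernel contains the two rotations, so it has dimension two. By Lemma \ref{lemmaScaling}, $f$ is non-constant and concentrates at $\pm n$, so $S_0\to1$.
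\end{proof}

\end{document}
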